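\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\begin{document}
\title{Magnetization Process of Spin-$S$ Quantum Antiferromagnets:\\
Absence of Jumps by the Stable Polynomial Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}

We prove that the zero-temperature magnetization of the XXZ antiferromagnet with $-1<\Delta\le1$ and single-ion anisotropy $D\ge0$ is a continuous function of the field, with an explicit logarithmic modulus of continuity. The spin and the dimension are arbitrary, so the $S=1$ Heisenberg chain and the square-lattice Heisenberg model are included. It follows that the energy error of a variational calculation bounds its magnetization error, uniformly in the field.
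\begin{itemize}
\item[] \textbf{PACS codes:} 05.30.-d, 75.10.Jm, 75.30.Kz, 75.60.Ej
\item[] \textbf{Key Words:} magnetization curve, metamagnetism, stable polynomial
\end{itemize}

Few quantum antiferromagnets can be solved in a magnetic field. The Bethe ansatz gives the zero-temperature magnetization curve $M(H)$ of the $S=1/2$ chain~\cite{BA}. For higher spin or higher dimension, our knowledge comes mainly from numerical work and effective theories.

In one dimension the main numerical tools are the density-matrix renormalization group (DMRG)~\cite{White} and its relatives. Hieida, Okunishi and Akutsu~\cite{HOA} carried the product-wavefunction renormalization group (PWFRG)~\cite{NO} over to quantum chains. With about twenty retained bases they reproduced the exact curves of two soluble chains at all fields. They also proposed the study of phase transitions at intermediate fields.

When there is no exact curve to compare with, accuracy at all fields cannot be taken for granted. A variational method controls the energy, and $M$ is a derivative of the energy. At a jump of $M(H)$, states with the same energy per site have different magnetizations, so no accuracy in the energy can fix $M$. Jumps are found numerically even in unfrustrated antiferromagnets, once the exchange is Ising-like~\cite{KT,ST}.

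Recently the quantum Lee--Yang theorem~\cite{SF} has led to rigorous algorithms for the ground-state energy of bipartite antiferromagnets~\cite{gap,Wei}. The result closest to ours is due to Wei and, independently, Jiang (see~\cite{Wei}): for unfrustrated XXZ couplings with $|\Delta|\le1$, the lowest energy is a convex function of the total $S^z$. Convexity still allows a straight segment, which is precisely a jump. Indeed the isotropic ferromagnet belongs to the same class and has one. Reflection positivity~\cite{DLS} bounds the susceptibility only at $H=0$, and the strict convexity theorem of~\cite{LT} concerns monotone classical height models. As far as we know, jumps have not been excluded even for the $S=1$ Heisenberg chain or the $S=1/2$ square-lattice Heisenberg model.

In this article we exclude them for every spin and in every dimension. We thereby obtain, for non-integrable models, a proven counterpart of the agreement at all fields observed in~\cite{HOA}.

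We place spins of size $S$ on the periodic lattice $(\mathbb Z/L\mathbb Z)^d$, with $L\ge4$ even, and take
\begin{equation}
\mathcal H=\sum_{\langle \mathbf r\mathbf r'\rangle}
\left(s^x_{\mathbf r}s^x_{\mathbf r'}+s^y_{\mathbf r}s^y_{\mathbf r'}
+\Delta s^z_{\mathbf r}s^z_{\mathbf r'}\right)
+D\sum_{\mathbf r}(s^z_{\mathbf r})^2-H\sum_{\mathbf r}s^z_{\mathbf r}.
\label{model}
\end{equation}
The ground-state energy per site tends to a concave function $e(H)$ as $L\to\infty$. By the usual argument of cutting boundary bonds, the error is $O(1/L)$ uniformly in $H$.

\head{Theorem.}
\emph{Let $-1<\Delta\le1$ and $D\ge0$. There is a constant $C$, depending only on $d,S,\Delta,D$, such that the following hold for all real $H$, with}
\[
\Omega(\varepsilon)=C\,[\log(1/\varepsilon)]^{-1/24}\qquad(0<\varepsilon<1).
\]
\begin{itemize}
\item[(i)] \emph{The magnetization $M(H)=-e'(H)$ exists, and $|M(H')-M(H)|\le\Omega(\varepsilon)$ whenever $|H'-H|\le\varepsilon$.}
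\item[(ii)] \emph{Every periodic state of the infinite lattice with energy per site at most $e(H)+\varepsilon$ has magnetization per site within $\Omega(\varepsilon)$ of $M(H)$.}
\item[(iii)] \emph{Every ground state of the finite lattice has magnetization per site within $\Omega(1/L)$ of $M(H)$.}
\end{itemize}

The theorem follows from an inequality for the finite lattice. Put $V=2SL^d$ and $N=\sum_{\mathbf r}(s^z_{\mathbf r}+S)$, and let $E(N)$ be the lowest zero-field energy in the sector $N$. For two sectors $N_-<N_+$ define $\nu=N_+-N_-$, $\rho=\nu/V\le1$ and
\[
\delta=\frac1V\max_{N_-\le N\le N_+}
\left[\frac{N_+-N}{\nu}E(N_-)+\frac{N-N_-}{\nu}E(N_+)-E(N)\right]\ge0 .
\]
Thus $\delta$ measures how far $E$ falls below its chord. We shall prove that, for some $C_0=C_0(d,S,\Delta,D)$,
\begin{equation}
\delta\ge\exp(-C_0\rho^{-24})\qquad\text{whenever } L>9/\rho .
\label{chord}
\end{equation}

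Let us first deduce the theorem. Suppose that $e$ is differentiable at $H$ and at $H'\in(H,H+\varepsilon]$, with $M(H')>M(H)$. Let $N_-$ and $N_+$ be ground-state sectors at these two fields. By concavity, $2S\rho\to M(H')-M(H)$ as $L\to\infty$. We have $E(N)\ge E(N_-)+H(N-N_-)$, and the slope of the chord is at most $H'$. Hence $\delta\le\varepsilon$, and (\ref{chord}) gives the bound in (i). Points of differentiability are dense, so the one-sided derivatives of $e$ agree everywhere and (i) follows.

For a state as in (ii), with magnetization $\tilde M$, the variational principle gives $e(H+s)\le e(H)+\varepsilon-s\tilde M$ for all real $s$. Taking $s=\pm\sqrt\varepsilon$, we get
\[
M(H-\sqrt\varepsilon)-\sqrt\varepsilon\le\tilde M\le M(H+\sqrt\varepsilon)+\sqrt\varepsilon .
\]
This proves (ii) after enlarging $C$. A ground state of the finite lattice obeys the same inequalities with $\varepsilon=O(1/L)$, which proves (iii).

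The proof of (\ref{chord}) uses four known properties of stable polynomials, which we now recall. A polynomial is \emph{stable} if it vanishes identically, or has no zero when all its variables have positive real part. Stability is preserved by products, differentiation, identification of variables, limits of bounded degree, and setting a variable to a value with nonnegative real part~\cite{COSW}.

\head{(P1) Stable operators}~\cite{SF,Wei}.
For a qubit write $\sigma^+=|1\rangle\langle0|$, $\sigma^-=|0\rangle\langle1|$, $n=|1\rangle\langle1|$ and $\bar n=1-n$. Let $A$ be an operator on qubits, whose entries may be polynomials in further variables. We call $A$ stable if its symbol
\[
\sum_{\mathbf n,\mathbf n'}\langle\mathbf n|A|\mathbf n'\rangle\prod_jz_j^{1-n_j}w_j^{n'_j}
\]
is stable in all variables. A ket has only the variables $z$, and a bra only the variables $w$. Products of stable operators, kets and bras are stable. Indeed, to sum over an intermediate index we multiply the symbols, identify the corresponding $z$ and $w$, and differentiate in that variable at zero.

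The following one-qubit operators are stable, as their symbols show:
\begin{equation}
\begin{array}{ll@{\qquad}ll}
1+\xi\sigma^+: & z+w+\xi, & \sigma^-+\xi n: & w(z+\xi),\\
n+\xi\sigma^+: & w+\xi, & \sigma^-+\xi\bar n: & z(w+\xi),\\
\bar n+\xi\sigma^+: & z+\xi, & \sigma^-+\xi\bar n+\eta n+\xi\eta\sigma^+: & (z+\eta)(w+\xi).
\end{array}
\label{list}
\end{equation}
So are $\sigma^+$ and $e^{sn}$ for real $s$. Next let
\[
h_{12}=-\tfrac12(\sigma_1^+\sigma_2^-+\sigma_1^-\sigma_2^+)+\Delta n_1n_2 .
\]
After a positive rescaling of the variables, the symbol of $e^{-\tau h_{12}}$ is the quadratic form
\[
e^{-\tau\Delta/2}(z_1z_2+w_1w_2)+\cosh\tfrac\tau2\,(z_1w_2+z_2w_1)+\sinh\tfrac\tau2\,(z_1w_1+z_2w_2).
\]
Up to a factor $1/2$, its eigenvalues are $e^{-\tau\Delta/2}\pm e^{\tau/2}$ and $-e^{-\tau\Delta/2}\pm e^{-\tau/2}$. For $\tau\ge0$ and $|\Delta|\le1$ only one of them is positive. If the form vanished at a vector with positive real parts, the real and imaginary parts of that vector would span a plane on which it is positive definite. Hence $e^{-\tau h_{12}}$ is stable.

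\head{(P2) Real roots}~\cite{hyp}.
Let $f$ be stable and homogeneous of degree $\nu$, with nonnegative coefficients. Let $x\ge0$ satisfy $f(x)>0$, and let $v$ be a real vector. Then, for each coordinate $j$,
\begin{equation}
f(x+\lambda v)=f(x)\prod_{\ell=1}^\nu(1+\lambda r_\ell),\qquad
\partial_j\log f(x+\lambda v)=\sum_\ell\frac{c_\ell}{1+\lambda r_\ell},
\label{roots}
\end{equation}
with $r_\ell$ real and $c_\ell\ge0$.

To see this, note that by homogeneity $f$ has no zero when all variables lie in the upper half-plane. Factoring $f$ in the $j$th variable shows that $\im(\partial_jf/f)\le0$ there. So $f(\zeta x+v)$ has only real roots in $\zeta$; if some coordinates of $x$ vanish, this follows by a limit. The real rational function $(\partial_jf/f)(\zeta x+v)$ vanishes at infinity and has nonpositive imaginary part for $\im\zeta>0$. Its poles are therefore simple, with positive residues. Setting $\zeta=1/\lambda$ gives (\ref{roots}).

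There are four consequences.
\begin{itemize}
\item[(A)] $\log f$ is concave, since $-\partial_v^2\log f(x)=\sum r_\ell^2$.
\item[(B)] $\sum r_\ell^2$ is nonincreasing in $x_j$, since its derivative is $-2\sum c_\ell r_\ell^2$.
\item[(C)] $\partial_j\partial_k\log f(x)\le0$, since $v\ge0$ forces all $r_\ell\ge0$.
\item[(D)] $|\partial_j\log f(x+\ii yv)|\le\partial_j\log f(x)$ for real $y$.
\end{itemize}

\head{(P3) Complex Rayleigh inequality.}
If $a_0+a_1\xi+a_2\eta+a_3\xi\eta$ is stable, with complex coefficients, then
\begin{equation}
|a_0a_3-a_1a_2|\le\re(a_0\bar a_3+a_1\bar a_2).
\label{ray}
\end{equation}
This is the classical condition for a M\"obius map to preserve a half-plane; see~\cite{Bra} for the real version. We include a proof.

Put $X=\re(a_0\bar a_2)$, $Y=\re(a_1\bar a_3)$ and $U=a_1\bar a_2+\bar a_0a_3$. Expansion gives $|U|^2-4XY=|a_0a_3-a_1a_2|^2$. The position of the root in $\eta$ shows that, for $\re\xi\ge0$,
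\[
0\le\re\left[(a_0+a_1\xi)\overline{(a_2+a_3\xi)}\right]=X+Y|\xi|^2+\re(U\xi).
\]
Imaginary $\xi$ gives $(\im U)^2\le4XY$, that is, $|a_0a_3-a_1a_2|\le|\re U|$. Suppose that $\re U<0$. Then the ray $\xi=-s\bar U$, $s>0$, gives $|U|^2\le4XY$, so $a_0a_3=a_1a_2$. The polynomial is then a product $(b_0+b_1\xi)(b_0'+b_1'\eta)$ of stable factors, and $\re U=2\re(b_1\bar b_0)\re(b_1'\bar b_0')\ge0$. This contradiction proves (\ref{ray}).

\head{(P4) Gurvits' inequality}~\cite{Gur}.
Let $f$ be stable and homogeneous of degree $V$ in $V$ variables, with nonnegative coefficients. If $f(z)\ge z_1\cdots z_V$ for all positive $z$, then the coefficient of $z_1\cdots z_V$ in $f$ is at least $V!/V^V\ge e^{-V}$.

\medskip
The idea of the proof of (\ref{chord}) is as follows. If $E(N)$ were nearly linear, the amplitude for adding $\nu$ particles slowly would hardly depend on when they are added. This lets us continue the intermediate state to a complex density of large modulus, proportional to a parameter $y$. Its energy is then at most linear in $y$, whereas (P3) forces it to be quadratic.

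We set
\begin{equation}
y=C_1\rho^{-4},\qquad\Theta=9y^6,
\label{par}
\end{equation}
with a large constant $C_1$. We assume that $L>9/\rho$ and $\delta\le e^{-2\Theta}$, and reach a contradiction in five steps. Constants in $O(\cdot)$ depend only on $d,S,\Delta,D$, and not on $C_1$, $\rho$ or $L$.

\head{Step 0. Qubit representation.}
Represent each spin by $2S$ qubits in a symmetric state, so that there are $V$ qubits and $N=\sum_jn_j$. Rotate one sublattice by $\pi$ about the $z$ axis, and use $(s^z)^2=S(S+1)-(s^x)^2-(s^y)^2$. Up to an affine function of $N$, the Hamiltonian becomes the restriction to the symmetric subspace of
\begin{equation}
K=\sum_{j\sim k}h_{jk}-D\sum_{j\approx k}(\sigma_j^+\sigma_k^-+\sigma_j^-\sigma_k^+).
\label{K}
\end{equation}
Here $j\sim k$ runs over the $2dSV$ pairs on adjacent sites, and $j\approx k$ over the $(2S-1)V/2$ pairs on a common site.

By the Perron--Frobenius theorem, $K$ has a unique lowest vector $\psi_N$ in each sector, with positive components. We normalize their sum to one. By uniqueness, $\psi_N$ is invariant under lattice symmetries and under permutations within a site. In particular it lies in the symmetric subspace, so we may work on the full qubit space. By (P1) and the Trotter formula, $e^{-\tau K}$ is stable. Applying it to a basis vector, normalizing and letting $\tau\to\infty$, we see that $|\psi_N\rangle$ and $\langle\psi_N|$ are stable.

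Write $\psi_\pm=\psi_{N_\pm}$, with $K\psi_\pm=E_\pm\psi_\pm$, and put
\[
G=K-E_+-\frac{E_+-E_-}{\nu}(N-N_+),\qquad B=\sum_j\sigma_j^+ .
\]
Then $G\psi_\pm=0$, and $G\ge-\delta V$ in all sectors between $N_-$ and $N_+$.

\head{Step 1. Choice of a time scale.}
Define $Z(\tau)=\langle\psi_+|e^{-\tau G+B}|\psi_-\rangle>0$. For $T>0$ and $t=(t_1,\dots,t_V)$ define
\begin{equation}
F(a,b,c,t)=\langle\psi_+|\,e^{cB}\,e^{-TG+bB/2}\prod_j(1+t_j\sigma_j^+)\;e^{-TG+aB/2}\,|\psi_-\rangle .
\label{F}
\end{equation}
This is a homogeneous polynomial of degree $\nu$ with nonnegative coefficients. It is stable by (P1) and the Trotter formula. Moreover
\[
F(1,1,0,0)=Z(2T),\qquad F(2,0,0,0)=F(0,2,0,0)=Z(T).
\]
So (A) gives $Z(2T)\ge Z(T)$, and repeated halving gives $Z(T)\ge Z(0)$.

To bound $Z(0)$, multiply the symbols of $\langle\psi_-|$ and $|\psi_+\rangle$, written in the same variables $z$, by $(V^{-1}\sum_jz_j)^\nu$. The product is stable and homogeneous of degree $V$. Its coefficients form a probability distribution, under which every variable has mean exponent one by symmetry. By the inequality of arithmetic and geometric means, (P4) applies. The coefficient of $z_1\cdots z_V$ is $\nu!\,V^{-\nu}Z(0)$, which is therefore at least $e^{-V}$.

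In the other direction, expand (\ref{F}) in powers of $B$, and use $\|B\|\le V$, $\|\psi_\pm\|\le1$ and $G\ge-\delta V$. With $\mathbf 1=(1,\dots,1)$ and $s\ge0$, this gives
\begin{equation}
\nu!\,V^{-\nu}F(1,1,0,s\mathbf 1)\le(1+s)^\nu e^{2T\delta V}.
\label{up}
\end{equation}
Thus $\Phi(\theta)=V^{-1}\log[\nu!\,V^{-\nu}Z(e^\theta)]$ satisfies $|\Phi(\theta)|\le1$ for $\theta\le2\Theta$.

Since $\langle\psi_+|G=0$, we also have
\[
\langle\psi_+|Be^{-\tau G+B}|\psi_-\rangle
=\frac{d}{ds}\Big|_{s=1}\langle\psi_+|e^{s(-\tau G+B)}|\psi_-\rangle
=\frac{d}{ds}\Big|_{s=1}s^\nu Z(s\tau).
\]
For $2T=e^\theta$ this reads $V^{-1}\partial_c\log F(1,1,0,0)=\rho+\Phi'(\theta)$.

The two functions $\Theta[\Phi(\theta)-\Phi(\theta-\log2)]$ and $\rho+\Phi'(\theta)$ are nonnegative. Because $|\Phi|\le1$, each has mean at most $2$ on $[\Theta,2\Theta]$. We fix a point $\theta$ of this interval where their sum is at most $4$, and set $2T=e^\theta$.

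For $t\ge0$, use (P2) to write
\begin{equation}
F(1+\lambda,1-\lambda,0,t)=F(1,1,0,t)\prod_{\ell=1}^\nu\bigl(1+\lambda r_\ell(t)\bigr).
\label{fac}
\end{equation}
The left side is positive for $-1\le\lambda\le1$, so $|r_\ell(t)|<1$. By (B), and by (\ref{fac}) at $\lambda=\pm1$,
\[
\sum_\ell r_\ell(t)^2\le\sum_\ell r_\ell(0)^2\le-\sum_\ell\log\bigl(1-r_\ell(0)^2\bigr)
=2\log\frac{Z(2T)}{Z(T)}\le\frac{8V}{\Theta}.
\]
For all $t\ge0$ we conclude that
\begin{equation}
\sum_\ell|r_\ell(t)|\le\frac V{y^3},\qquad
|\partial_c\log F(1+\ii y,1-\ii y,0,t)|\le4V.
\label{small}
\end{equation}
The first bound uses the Schwarz inequality and (\ref{par}). The second uses (D), (C) and the choice of $\theta$.

\head{Step 2. A real and a complex expectation.}
The function $\log F(1,1,0,u\mathbf 1)$ is convex in $\log u$, and its slope runs from $0$ to $\nu$. Fix $u>0$ where the slope is $\nu/2$. If $u<1$, convexity and (\ref{up}) give
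\[
\frac\nu2\log\frac1u\le\log\frac{F(1,1,0,\mathbf 1)}{F(1,1,0,0)}\le\nu\log2+2V .
\]
So $1/u\le4e^{4/\rho}$ in every case.

Let $\omega(A)$ be the linear functional proportional to
\[
\langle\psi_+|\,e^{-TG+bB/2}\,A\,e^{uB}\,e^{-TG+aB/2}\,|\psi_-\rangle,
\qquad a=1+\ii y,\quad b=1-\ii y,
\]
with $\omega(1)=1$. The normalizing factor is nonzero by (\ref{fac}). Let $\omega_0$ be the same functional with $a=b=1$. Both have the symmetries of $K$ noted in Step 0, and both send stable operators to stable polynomials.

Put $P_j=u\sigma_j^+$ and $Q_j=\sigma_j^-/u$. The operators (\ref{list}) remain stable with $P,Q$ in place of $\sigma^+,\sigma^-$. By the choice of $u$, $\omega_0(P_j)=\rho/2$. Let $1$ and $2$ be qubits on adjacent sites, and write
\[
p=\omega(P_1),\quad\kappa=\omega(P_1P_2),\quad\kappa_0=\omega_0(P_1P_2),\quad
\gamma=\omega(n_1P_2),\quad\alpha=\omega(Q_1P_2).
\]
These do not depend on the pair or on its order. If $S\ge1$, primed letters denote the same quantities for two qubits on one site. Note that $\kappa_0,\kappa_0'\ge0$. We claim that
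\begin{equation}
p=\rho/2+O(1/y),\qquad\kappa=\kappa_0+O(1/y),\qquad\kappa'=\kappa_0'+O(1/y).
\label{transfer}
\end{equation}

For $\phi\in[-1,1]^V$ let $A_s=\prod_j(1+s\phi_jP_j)$. Inserting $A_s$ changes $t_j$ from $u$ to $u(1+s\phi_j)$. By stability, the polynomials $\omega(A_s)$ and $\omega_0(A_s)$ have no zero in the disc $|s|<1$. Their degrees are at most $\nu$. Hence
\[
g(s)=\log\omega(A_s)-\log\omega_0(A_s)=g_1s+g_2s^2+\cdots
\]
has all its Taylor coefficients bounded by $2V$.

For real $|s|<1$, eq.~(\ref{fac}) expresses $g(s)$ as the difference of two sums $\sum_\ell\log(1+\ii yr_\ell(t))$. So (\ref{small}) gives $|g(s)|\le2V/y^2$. Evaluating $g(s)\pm g(-s)$ at $s=y^{-1/2}$, we obtain $g_1,g_2=O(V/y)$.

With $\phi=\mathbf 1$, the bound on $g_1$ is the first claim. Next, $2g_2=\sum_{j,k}\phi_jW_{jk}\phi_k$, with the symmetric matrix
\[
W_{jk}=[\omega(P_jP_k)-p^2]-[\omega_0(P_jP_k)-\rho^2/4].
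\]
By polarization, $\sum\phi_jW_{jk}\phi_k'=O(V/y)$ for all $\phi,\phi'\in[-1,1]^V$. Given a permutation $\pi$ of the qubits, take $\phi'_{\pi(j)}=\phi_j$ and average over independent signs $\phi_j$. This gives $\sum_jW_{j,\pi(j)}=O(V/y)$. If $\pi$ is a unit translation, or a cyclic shift within every site, all $V$ terms are equal. This proves (\ref{transfer}).

\head{Step 3. A lower bound on $\kappa$.}
Consider the matrix
\[
\Gamma_{jk}=\rho^2/4-\omega_0(P_jP_k)=-u^2\,\partial_{t_j}\partial_{t_k}\log F(1,1,0,u\mathbf 1).
\]
Its entries are nonnegative by (C). Their sum is $-\partial_s^2\log\omega_0(A_s)$ at $s=0$, for $\phi=\mathbf 1$. This is at most $\nu$, because $\omega_0(A_s)$ has no zero in the unit disc. By symmetry, each row sum is at most $\rho$.

Let $R=\lceil8/\rho\rceil$, so that $R\le9/\rho<L$. Translate qubit $1$ by $1,\dots,R$ lattice steps along an axis. One of these $R$ distinct qubits, say $k$, has $\Gamma_{1k}\le\rho^2/8$. Therefore $\omega_0(P_1P_k)\ge\rho^2/8$.

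By (A), $\Gamma$ is the Gram matrix of vectors $\mathbf v_j$. Since $P_j^2=0$, we have $|\mathbf v_j|^2=\rho^2/4$, and hence $\omega_0(P_jP_k)=\frac12|\mathbf v_j-\mathbf v_k|^2$. The triangle inequality along the axis now gives $R^2\kappa_0\ge\rho^2/8$. Thus $\rho^4/648\le\kappa_0\le\rho^2/4$. Since $1/y=\rho^4/C_1$, for large $C_1$ eq.~(\ref{transfer}) yields
\begin{equation}
\rho/4\le|p|\le\rho,\qquad\rho^4/1296\le|\kappa|\le\rho^2 .
\label{kappa}
\end{equation}

\head{Step 4. Density and energy.}
All derivatives in this step are taken at $(1+\ii y,1-\ii y,0,u\mathbf 1)$. Euler's identity, with $a+b=2$, reads
\[
2\,\partial_b\log F=\nu-Vp-a(\partial_a-\partial_b)\log F .
\]
By (\ref{fac}) and (\ref{small}), $|(\partial_a-\partial_b)\log F|\le V/y^3$. So (\ref{transfer}) gives $\partial_b\log F=V[\rho/4+O(1/y)]$. Counting the particles created after the insertion gives $\omega(N)=N_+-b\,\partial_b\log F$. For large $C_1$ it follows that
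\begin{equation}
y\nu/5\le|\omega(N)-N_+|\le y\nu,\qquad|\omega(n_1)|\ge y\rho/10 .
\label{density}
\end{equation}

For the energy, commute $-TG+bB/2$ through its own exponential and use $\langle\psi_+|G=0$. This gives
\[
\omega(G)=\frac b{2T}\left[\frac{Vp}u-\partial_c\log F\right].
\]
Hence $|\omega(G)|\le2ye^{-\Theta}(4e^{4/\rho}+4)V\le V$. Since $E_\pm=O(V)$, the definition of $G$ and (\ref{density}) give $\omega(K)=O(yV)$. By (\ref{K}) and symmetry, this says
\begin{equation}
\alpha+D'\alpha'=\Delta\,\omega(n_1n_2)+O(y),\qquad D'=\frac{(2S-1)D}{2dS}\ge0 .
\label{energy}
\end{equation}

We now apply (\ref{ray}) to the expectations of the stable operators
\[
(A_1+\xi P_1)(1+\eta P_2),\qquad(A_1+\xi P_1)(A_2+\eta P_2),\qquad(Q_1+\xi A_1)(1+\eta P_2),
\]
where each $A_j$ is $n_j$ or $\bar n_j$. The right side of (\ref{ray}) is nonnegative for every choice, and it is additive in each $A_j$. Its value for $A_j=n_j$ is thus at most its sum over all choices, which is its value for $A_j=1$. With $q=\omega(Q_1)$, we obtain
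\begin{align}
|\omega(n_1)\kappa-p\gamma|&\le|\kappa|+|p|^2,\label{R1}\\
|\omega(n_1n_2)\kappa-\gamma^2|&\le|\kappa|+|p|^2,\label{R2}\\
|q\gamma-\omega(n_1)\alpha|&\le|q||p|+|\alpha|.\label{R3}
\end{align}
The same inequalities hold for two qubits on one site. Finally we apply (\ref{ray}) to the expectation of $(Q_1+\xi\bar n_1+\eta n_1+\xi\eta P_1)P_2$. Its coefficients are $\alpha$, $p-\gamma$, $\gamma$ and $\kappa$, so
\begin{equation}
|\alpha\kappa+\gamma^2|+|\gamma|^2\le|\alpha\kappa|+2|p||\gamma| .
\label{R4}
\end{equation}

From (\ref{R1}), (\ref{kappa}) and (\ref{density}) we get
\begin{equation}
\gamma=\omega(n_1)\kappa/p+O(1),\qquad|\gamma|\ge y|\kappa|/10-O(1).
\label{gamma}
\end{equation}
The first relation also holds for $\gamma'$ and $\kappa'$. Here we use $|\kappa'|\le\rho^2$, which follows from $\Gamma_{jk}\ge0$ and (\ref{transfer}).

We next eliminate $\alpha'$ from (\ref{energy}). The factor $1+\eta P_2$ only changes $t_2$ to $u(1+\eta)$. So $q+\eta\alpha$ vanishes identically or has no zero for $\re\eta>-1$, and hence $|\alpha|\le|q|$. Likewise $|\alpha'|\le|q|$. Dividing (\ref{R3}) by $|\omega(n_1)|$, and using (\ref{gamma}), (\ref{density}) and (\ref{transfer}), we find
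\[
\alpha=\frac qp\,[\kappa_0+O(1/y)],\qquad\alpha'=\frac qp\,[\kappa_0'+O(1/y)].
\]
As $y\kappa_0\ge C_1/648$, we may write $\alpha=\chi\,(\alpha+D'\alpha')$, where
\[
\chi=\chi_0+O(1/C_1),\qquad\chi_0=\frac{\kappa_0}{\kappa_0+D'\kappa_0'}\in(0,1].
\]
If $D'=0$ we simply take $\chi=\chi_0=1$.

Equations (\ref{energy}) and (\ref{R2}) now give $\alpha\kappa=\chi\Delta\gamma^2+O(y|\kappa|+1)$. Substituting into (\ref{R4}),
\begin{equation}
\bigl(|1+\chi\Delta|+1-|\chi\Delta|\bigr)\,|\gamma|^2\le O(y|\kappa|+|\gamma|+1).
\label{last}
\end{equation}
With $\chi_0$ in place of $\chi$, the bracket is at least $2\min(1,1+\Delta)$. For large $C_1$ it is therefore at least $\min(1,1+\Delta)$, which is positive because $\Delta>-1$.

By (\ref{gamma}), the right side of (\ref{last}) is $O(|\gamma|+1)$. Thus $|\gamma|=O(1)$, and so $y|\kappa|=O(1)$. But (\ref{kappa}) says that $y|\kappa|\ge C_1/1296$. For large $C_1$ this is a contradiction. This proves (\ref{chord}) with $C_0=18C_1^6$, and with it the theorem. \hfill$\square$

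\medskip
It is useful to compare this proof with that of convexity in~\cite{Wei}. Both start from (P1). There, Newton's inequalities compare the growth rates of neighboring sectors. That argument works on every graph and also at $\Delta=-1$, so it cannot distinguish the antiferromagnet from systems that do jump. Our argument uses the connectedness of the lattice in Step 3, the symmetry between the two ends of a bond in (\ref{R2}), and $\Delta>-1$ in (\ref{last}). Isolated dimers, ferrimagnets and the ferromagnet violate these three conditions, respectively, and each of them has a jump. The logarithmic form of $\Omega$ resembles the Craig--Simon bound for the integrated density of states of non-interacting particles~\cite{CS}.

We now describe three applications.

\begin{flushleft}
(a) Heisenberg chains of arbitrary spin
\end{flushleft}

Take $d=1$ and $\Delta=1$. The curve $M(H)$ passes through every value from $0$ to $S$. In particular, for the $S=1$ Haldane chain the magnetization rises continuously from zero at the lower critical field $H_{c1}=\sup\{H:M(H)=0\}$, and reaches saturation continuously. No transition at an intermediate field can involve a jump of $M$, and any plateau is entered and left continuously. The same is true for every $D\ge0$.

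\begin{flushleft}
(b) Square and cubic lattices
\end{flushleft}

For $S=1/2$, eq.~(\ref{K}) describes hard-core bosons with hopping amplitude $1/2$ and nearest-neighbor interaction $\Delta$. For $-1<\Delta\le1$ their ground-state density is continuous in the chemical potential, so phases of different density never coexist. The lower end of this range is sharp, since at $\Delta=-1$ the magnetization jumps from $-1/2$ to $1/2$ at $H=0$. The jumps found numerically for $\Delta>1$~\cite{KT} indicate that the upper end is sharp as well.

\begin{flushleft}
(c) Curves computed with $m$ retained bases
\end{flushleft}

The DMRG and the PWFRG produce matrix product states. Part (ii) converts a bound on the energy error of such a state into a bound on its magnetization error, with one constant for all fields, including the critical ones.

Accurate states of this form exist. For $d=1$ and large $m$, take a product of exact ground states of open blocks of $2\lfloor\log m/\log(2S+1)\rfloor$ sites. It needs at most $m$ bases at every cut, and its energy error per site is $O(1/\log m)$. Consequently the $M$--$H$ curves of any periodic states at least as good in energy, and in particular of the optimal ones, converge uniformly to the true curve as $m\to\infty$.

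\bigskip
In summary, the magnetization curve of the model (\ref{model}) has no jump for $-1<\Delta\le1$ and $D\ge0$, whatever the spin and the dimension. Finite-size curves, and variational curves whose energy error tends to zero, converge to it uniformly in the field.

The result has three limitations. First, the modulus $\Omega$ is much weaker than the square-root behavior expected at the critical fields of a chain, and it is too weak to give practical error bars. Second, we bound the magnetization error in terms of the energy error, but we do not prove that the PWFRG iteration reaches a state of low energy. Third, the bilinear-biquadratic chains computed in~\cite{HOA} are not covered, because (P1) does not apply to the biquadratic term. A power-law modulus, and an extension to the Affleck--Kennedy--Lieb--Tasaki chain, are natural next problems.

\end{document}
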